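\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Real}{Re}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title[Zeros and stream lines of generic eigenforms]{Zeros and stream lines of the eigenforms of the Hodge Laplacian for generic metrics on 3-manifolds}
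\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Enciso and Peralta-Salas asked whether the number of zeros of the eigenforms of the Hodge Laplacian generically increases with the eigenvalue. For exact forms this is the generic version of a problem of Yau. We answer in the negative, both for exact and for co-exact forms. There are open sets of metrics on the $3$-torus where, generically, an arbitrarily large proportion of the co-exact eigenforms have no zeros at all. We count exactly the critical points and nodal domains of an equally large proportion of the scalar eigenfunctions. We also prove that, for a generic metric on any closed oriented $3$-manifold, no eigenfield of the curl operator has a nonconstant $C^1$ first integral, and each of them has positive topological entropy or sensitive dependence on initial conditions.
\end{abstract}
\maketitle

\section{Introduction and statement of results}
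\label{S.intro}

Uhlenbeck~\cite{Uh76} proved that the Laplacian of a generic metric has simple eigenvalues and Morse eigenfunctions. Enciso and Peralta-Salas~\cite{EP12} obtained the counterpart for $1$-forms on a closed $3$-manifold: generically, the nonzero eigenvalues of the Hodge Laplacian are simple and the eigenforms have only hyperbolic zeros. Each eigenform is then either the differential of a scalar eigenfunction or an eigenform of the Beltrami operator $*_gd$, and it has finitely many zeros. In this paper we study how many zeros there are, and what the flow of a co-exact eigenform looks like away from them.

The first question goes back to Yau~\cite[Problem 76]{Ya82}, who asked whether the number of critical points of an eigenfunction increases with the eigenvalue. Jakobson and Nadirashvili~\cite{JN99} found a metric on the $2$-torus for which it does not. In a similar vein, Jung and Zelditch~\cite{JZ20} found $3$-manifolds on which most eigenfunctions have just two nodal domains. These metrics have continuous symmetries, so they say nothing about the generic case, where the random wave model suggests that the number of zeros should grow like the cube of the frequency. It was therefore asked in~\cite{EP12} whether the number of zeros of the eigenforms is generically increasing. Recent work on critical points on surfaces, and on the zeros of Beltrami eigenforms, can be found in~\cite{GY26,CK26}.

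We show that the answer is negative, by computing the number of zeros of most eigenforms. Let $\TT^3:=\RR^3/2\pi\ZZ^3$. We say that a metric $g$ on $\TT^3$ has {\em property $P(\ep,\la)$} if, counting eigenvalues with multiplicity, the following conditions hold:
\begin{enumerate}
\item More than a fraction $1-\ep$ of the nonzero eigenvalues of $*_gd$ in $[-\la,\la]$ have only nowhere vanishing eigenforms.
\item More than a fraction $1-\ep$ of the eigenvalues $\tau^2\leq\la^2$ of the scalar Laplacian can be labeled by distinct vectors $k\in\ZZ^3$, with $\big||k|-|\tau|\big|<\ep\la$, so that every corresponding eigenfunction has exactly $8|k_1|$ critical points and $2\gcd(k)$ nodal domains. The critical points are nondegenerate and lie off the nodal set.
\end{enumerate}

\begin{theorem}\label{T.zeros}
There is an integer $r_0$ such that, for every $\ep>0$, there exists a nonempty $C^{r_0}$-open set $\cU$ of metrics on $\TT^3$ with the following properties.
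\begin{enumerate}
\item[(a)] For $r_0\leq r\leq\infty$, a residual subset of the $C^r$ metrics in $\cU$ satisfy $P(\ep,\la)$ for arbitrarily large values of $\la$.
\item[(b)] For every smooth $g\in\cU$ and almost every constant symmetric matrix $t$ with $g+t\in\cU$, the metric $g+t$ satisfies $P(\ep,\la)$ for all large $\la$.
\end{enumerate}
\end{theorem}

Part (b) shows that the phenomenon is typical in the sense of measure, and not only in that of Baire category.

\begin{corollary}\label{C.Yau}
If $\ep$ is small, a generic metric in $\cU$ has infinitely many co-exact eigenforms without zeros, and the number of critical points of its $n$-th eigenfunction is not eventually nondecreasing in $n$. Moreover, the eigenfunctions with exactly two nodal domains have upper density at least $1/\zeta(3)-O(\ep)$.
\end{corollary}

The second question comes from hydrodynamics. The vector field dual to an eigenform of $*_gd$ is a steady Euler flow. Arnold~\cite{Ar65} showed that, under suitable nondegeneracy hypotheses, steady flows whose velocity and vorticity are not collinear are integrable, and he suggested that Beltrami flows should typically have complicated stream lines. Chaos is known to occur almost surely for Gaussian random Beltrami fields in $\RR^3$~\cite{EPR23}. For generic metrics on $\TT^3$, Etnyre and Ghrist~\cite{EG05} showed that each eigenfield has a hyperbolic zero or a hyperbolic periodic orbit, subject to the nondegeneracy results later proved in~\cite{EP12}. We establish generic nonintegrability on every manifold and for every eigenfield, with or without zeros.

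\begin{theorem}\label{T.flow}
Let $M$ be a closed, connected, oriented $3$-manifold and let $2\leq r\leq\infty$. For a residual set of $C^r$ metrics $g$, the flow of every eigenform $u$ of $*_gd$ with nonzero eigenvalue has the following properties.
\begin{enumerate}
\item Every nonempty open set meets either a hyperbolic periodic orbit that has a transverse homoclinic orbit, or a stream line whose closure contains a zero of $u$.
\item Every $C^1$ first integral is constant.
\item Either the flow has positive topological entropy, or it has sensitive dependence on initial conditions and no nonconstant continuous first integral. If $u$ has no zeros, the entropy is positive and the periodic orbits are dense.
\end{enumerate}
\end{theorem}

Here sensitive dependence means that, for some $\delta>0$, every nonempty open set has an image under the flow of diameter at least $\delta$. By (i), the hypothesis of the instability criterion used in~\cite{EG05} holds generically on every closed oriented $3$-manifold. The two theorems together show that, for a generic metric in $\cU$, the Beltrami eigenfields with positive entropy have upper density at least $1-\ep$.

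Let us indicate the ideas involved and their origin. The set $\cU$ consists of nearly flat metrics, so KAM tori fill most of the phase space. They carry quasimodes, as in the work of Colin de Verdi\`ere~\cite{CV77} and Lazutkin~\cite{La93}. Since these tori are graphs over $\TT^3$, each quasimode is a single wave on the whole manifold. For the Beltrami operator this wave is circularly polarized, so its real part never vanishes. For the scalar Laplacian, its critical points lie on four curves, along which they can be counted. Separating quasi-eigenvalues by means of a parameter, and then comparing with Weyl's law, is an idea used in~\cite{MO05,Go23,GH22} to study quantum limits. Here we need it to identify individual eigenforms in the $C^4$ norm.

Theorem~\ref{T.flow} rests on the correspondence between Beltrami and Reeb fields~\cite{EG00} and on deep results about generic Reeb flows~\cite{Ir15,CDHR24,CHR25}. These results do not apply directly, because an eigenform with zeros is not a contact form and its zeros cannot be perturbed away. We get around this by transplanting the stream lines that stay away from the zeros to a different closed manifold.

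Several questions remain open. We do not decide whether the number of critical points of scalar eigenfunctions generically tends to infinity, but only that it need not be monotone. Theorem~\ref{T.zeros} is limited to the torus and to large $r$. We also cannot exclude the second alternative in Theorem~\ref{T.flow}(iii).

Section~\ref{S.lemmas} collects some preliminary results. Theorem~\ref{T.zeros} and Corollary~\ref{C.Yau} are proved in Section~\ref{S.torus}, and Theorem~\ref{T.flow} in Section~\ref{S.flow}.

\section{Some preliminary lemmas}
\label{S.lemmas}

We denote by $\cG^r(M)$ the space of $C^r$ metrics and by $u^\sharp$ the vector field dual to a $1$-form $u$. The nonzero eigenvalues of $*_gd$ are listed as $\cdots\leq\la_{-1}<0<\la_1\leq\cdots$. By perturbation theory and elliptic estimates, they depend continuously on $g\in\cG^2(M)$, and the corresponding spectral subspaces depend continuously on $g$ in the $C^1$ norm. The same holds for the scalar Laplacian, with the $C^2$ norm.

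Let $\cS_n\subset\cG^r(M)$ be the set of metrics for which $\la_n$ is simple and its eigenform $u_n$ has only hyperbolic zeros. This set is $C^2$-open, and it is dense for every finite $r\geq2$ by~\cite[Theorem 1.1]{EP12}. As smooth metrics are dense in each $\cG^r(M)$, it is also dense for $r=\infty$.

If $*_gdu=\la u$ with $\la\neq0$, the field $u^\sharp$ preserves volume and
\[
u\wedge du=\la|u|^2\,d\mathrm{vol}_g\,,\qquad i_{u^\sharp}du=0\,.
\]
Hence $u$ is a contact form away from its zeros, with Reeb field $u^\sharp/|u|^2$. The next lemma is a perturbative version of the converse~\cite{EG00}.

\begin{lemma}\label{L.metric}
Let $g$ be smooth, let $*_gdu=\la u$ with $\la\neq0$, and let $K$ be a compact set on which $u$ does not vanish. If $f$ is supported in $K$ and is small in $C^\infty$, there is a metric $g_f$ such that $*_{g_f}d(e^fu)=\la e^fu$. Moreover, $g_f\to g$ in $C^\infty$ as $f\to0$.
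\end{lemma}

\begin{proof}
Put $u':=e^fu$ and $w:=\la^{-1}*_gdu'-u'$, which is small and supported in $K$. The $g$-symmetric endomorphism
\[
A:=I+\frac{w\otimes u'+u'\otimes w}{|u'|^2}-\frac{\langle w,u'\rangle}{|u'|^4}\,u'\otimes u'
\]
is close to the identity and satisfies $Au'=u'+w$. Let $g_f$ be the metric with matrix $(\det A)A^{-1}$ in a $g$-orthonormal frame. Then $*_{g_f}=*_gA$ on $1$-forms, so $du'=\la*_{g_f}u'$.
\end{proof}

\begin{lemma}\label{L.ext}
Let $u$ be a smooth eigenform of $*_gd$ with nonzero eigenvalue and hyperbolic zeros, and let $N$ be an open neighborhood of its zero set. Then a neighborhood of $M\setminus N$ embeds in a closed $3$-manifold $Y$ carrying a contact form $\alpha$ that agrees with $u$ near $M\setminus N$.
\end{lemma}

\begin{proof}
Reversing the orientation if necessary, we may assume that the eigenvalue is positive. Since $\chi(M)=0$, the zeros split into pairs with indices $+1$ and $-1$. Remove a small ball in $N$ around each zero, and join the two boundary spheres of each pair by a cylinder $S^2\times[0,1]$, compatibly with the orientation. This gives a closed oriented manifold $Y$.

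Trivialize $T^*Y$. As $\pi_2(SO(3))=0$, the degree of $u/|u|$ on each boundary sphere is the index of the corresponding zero. The total degree on the boundary of each cylinder therefore vanishes, and $u$ extends to a nowhere vanishing $1$-form on $Y$.

By~\cite[Theorem 1.1]{BEM15}, an almost contact structure that is a genuine contact structure near a closed set is homotopic, relative to that set, to a contact structure. This extends $\ker u$ from a neighborhood of $M\setminus N$ to a cooriented contact structure on $Y$. We choose a defining form that equals $u$ near $M\setminus N$.
\end{proof}

We now turn to the torus, with its Euclidean metric $g_0$. For small $\beta,\gamma>0$, set
\[
D:=\{\om\in\RR^3:\om_1\geq\beta,\ |\om|\leq2\},\quad
\Om:=\{\om\in D:|\om\cdot l|\geq\gamma|l|^{-3}\ \ \forall\, l\in\ZZ^3\setminus0\}.
\]
The measure of $D\setminus\Om$ is $O(\gamma)$. If $\om\in\Om$ and $F$ has zero mean, Fourier series give a solution of
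\begin{equation}\label{cohom}
\om\cdot\nabla\chi=F\,,\qquad \|\chi\|_{C^j}\leq C_j\gamma^{-1}\|F\|_{C^{j+7}}\,.
\end{equation}
We need the KAM theorem for the Hamiltonian $\frac12|\xi|_g^2$, in the following form.

\begin{theorem}[{\cite{Po82}}]\label{T.KAM}
There is an integer $r_0\geq30$, independent of $\beta$ and $\gamma$, with the following property. If $g$ is smooth and $\|g-g_0\|_{C^{r_0}}$ is small enough in terms of $\beta$ and $\gamma$, there are $1$-forms $\eta_\om$ and diffeomorphisms $\varphi_\om$ of $\TT^3$, depending smoothly on $\om\in D$, such that
\[
\|\eta_\om-\om\|_{C^{30}(D\times\TT^3)}+\|\varphi_\om-\mathrm{id}\|_{C^{30}(D\times\TT^3)}\leq C_{\beta,\gamma}\|g-g_0\|_{C^{r_0}}\,.
\]
For $\om\in\Om$, the form $\eta_\om$ is closed, it has constant length $h(\om):=|\eta_\om|_g$, and $(\varphi_\om)_*\om=\eta_\om^\sharp$. All the higher norms of $\eta_\om$ and $\varphi_\om$ remain bounded when $g$ ranges over a $C^\infty$-bounded set.
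\end{theorem}

Let $c(\om)\in\RR^3$ be the mean of $\eta_\om$, so that $c$ is $C^1$-close to the identity. Let $m_\om\,dx$ be the image of the normalized Lebesgue measure under $\varphi_\om$. For $\om\in\Om$ we then have
\begin{equation}\label{torus}
\eta_\om=c(\om)+d\psi_\om\,,\qquad \Div(m_\om\eta_\om^\sharp)=0\,,\qquad\int\eta_\om^\sharp\, m_\om\,dx=\om\,,
\end{equation}
where $\psi_\om$ is a function on $\TT^3$ and $\Div$ is the Euclidean divergence.

\section{Analysis of the eigenforms on the torus}
\label{S.torus}

The open set in Theorem~\ref{T.zeros} will be
\begin{equation}\label{U}
\cU:=\big\{g:\|g-(1+\theta b)g_0\|_{C^{r_0}}<\theta^2\big\}\,,\qquad b:=\cos x_2+\cos x_3\,,
\end{equation}
where $\beta$, $\gamma$ and $\theta$ are chosen small, in this order. The constants in error terms involving only $\theta$ depend only on $\beta$ and $\gamma$. All other constants may also depend on $C^\infty$ bounds for the metric.

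It is convenient to treat exact and co-exact forms together. With $\sigma:=|g|^{1/2}g^{-1}$, the equations $*_gdu=\pm\la u$ and $\Delta_gf=\la^2f$ take the form
\begin{equation}\label{system}
\cD W=\la\,\Si_gW\,,\qquad\la>0\,.
\end{equation}
In the first two cases,
\[
W=u\,,\qquad \cD=\pm\nabla\times\,,\qquad \Si_g=\sigma\,,
\]
while in the third
\[
W=(f,w)\,,\qquad \cD W=(-\Div w,\nabla f)\,,\qquad \Si_g=\mathrm{diag}(|g|^{1/2},\sigma^{-1})\,.
\]
In each case $\cD$ is a real, formally self-adjoint operator with constant coefficients, and $\Si_g^{-1}\cD$ is self-adjoint in $L^2(\Si_g\,dx)$. By Weyl's law (see~\cite{Ba19} for the Beltrami operator), the number of its eigenvalues in $(0,\la]$ is
\begin{equation}\label{Weyl}
\Big(\frac{\mathrm{Vol}(\TT^3,g)}{6\pi^2}+o(1)\Big)\la^3=\Big(\frac{4\pi}3+O(\theta)+o(1)\Big)\la^3\,.
\end{equation}

Let $\cD(\xi)$ be the Hermitian matrix by which $\cD$ acts on waves with phase $e^{i\xi\cdot x}$. In all three cases, $|\xi|_g$ is a simple eigenvalue of $\Si_g^{-1}\cD(\xi)$. We take $\xi=\eta_\om(x)$ and choose an eigenvector $v$, smooth in $(\om,x)$, with $\bar v\cdot\Si_gv=1$. This is possible because $D$ is convex and $\eta_\om$ is close to $\om$. In the scalar case we take
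\begin{equation}\label{vscalar}
v=(2|g|^{1/2})^{-1/2}\big(1,\,i\sigma\xi/|\xi|_g\big)\,.
\end{equation}
Since $\bar v$ is an eigenvector with eigenvalue $-|\xi|_g$, the real and imaginary parts of $v$ are linearly independent. First order perturbation theory gives
\begin{equation}\label{HF}
\bar v\cdot\cD(\zeta)v=\frac{\zeta\cdot\xi^\sharp}{|\xi|_g}\,,\qquad
-|\xi|_g\,\bar v\cdot\partial_t\Si_{g+t}\big|_{t=0}\,v=\partial_t|\xi|_{g+t}\big|_{t=0}=-\frac{\xi^\sharp\otimes\xi^\sharp}{2|\xi|_g}\,.
\end{equation}
We therefore define, for $\om\in D$,
\[
G(\om):=-\int\frac{\eta_\om^\sharp\otimes\eta_\om^\sharp}{2|\eta_\om|_g}\,m_\om\,dx\,.
\]
This map is $O(\theta)$-close in $C^1$ to $\om\mapsto-\om\otimes\om/(2|\om|)$, which is bi-Lipschitz on the convex set $D$ because $\om_1\geq\beta$. For small $\theta$ it follows that
\begin{equation}\label{bilip}
|G(\om)-G(\om')|\geq C^{-1}|\om-\om'|\,.
\end{equation}

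\subsection{Quasimodes}

\begin{lemma}\label{L.quasi}
Let $g\in\cU$ be smooth and let $\La$ be large. Suppose that $\om\in\Om$ and $k\in\ZZ^3$ are such that $\kappa:=k-\La c(\om)$ has length at most $1$. For each constant symmetric matrix $t=O(\La^{-1})$ there are a real number $E(t)$ and a complex vector-valued function $W$ such that, in every $C^j$ norm,
\begin{gather}
e^{-i\Phi}\big(\cD-E(t)\,\Si_{g+t}\big)W=O(\La^{-40})\,,\label{q1}\\
e^{-i\Phi}W=m_\om^{1/2}e^{-i\chi}v+O(\La^{-1})\,.\label{q2}
\end{gather}
Here $\Phi:=k\cdot x+\La\psi_\om$, and $\chi$ is a real function on $\TT^3$ that is bounded in every $C^j$. Furthermore,
\begin{gather}
E(t)=\La h(\om)+\frac{\kappa\cdot\om}{h(\om)}+R(\om,t)+O(\La^{-1})\,,\label{q3}\\
\nabla_tE=\La G(\om)+O(1)\,,\label{q4}
\end{gather}
where $R$ is bounded and Lipschitz in $\om$, uniformly in $\La$ and $t$.
\end{lemma}

\begin{proof}
We drop $\om$ from the notation and write $\Si:=\Si_g$ and $\Si_{g+t}=\Si+\La^{-1}\Theta$, so that $\Theta$ is bounded in $C^\infty$. Set $W=e^{i\Phi}a$ and $E=\La h+\mu$. As $d\Phi=\La\eta+\kappa$, Eq.~\eqref{system} becomes
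\begin{equation}\label{amp}
\La Pa+La=\mu(\Si+\La^{-1}\Theta)a\,,
\end{equation}
where
\[
P:=\cD(\eta)-h\Si\,,\qquad L:=\cD+\cD(\kappa)-h\Theta\,.
\]
The matrix $P$ is Hermitian and its kernel is spanned by $v$. Thus $Pa=F$ is solvable exactly when $\bar v\cdot F=0$.

Consider the scalar operator $Tf:=\bar v\cdot L(fv)$. It is formally self-adjoint in $L^2(dx)$. By~\eqref{HF}, with $X:=\eta^\sharp/h$,
\[
T=-i\Big(X\cdot\nabla+\frac12\Div X\Big)+V\,,\qquad V:=\kappa\cdot X-h\,\bar v\cdot\Theta v+\Real(\bar v\cdot\cD v)\,.
\]
Let $\mu_0:=\int Vm\,dx$. Since $X$ is conjugate to the constant field $\om/h$, Eq.~\eqref{cohom} provides a real solution of $X\cdot\nabla\chi=V-\mu_0$, which we normalize to have zero mean. The function $f_0:=m^{1/2}e^{-i\chi}$ does not vanish, and~\eqref{torus} gives
\[
(T-\mu_0)(f_0f)=-if_0\,X\cdot\nabla f\,.
\]
Consequently $Tf_0=\mu_0f_0$. By~\eqref{cohom} again, $(T-\mu_0)f=F$ has a smooth solution, with uniform estimates, whenever $F$ is smooth and orthogonal to $f_0$.

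We now expand $a=\sum\La^{-j}a_j$ and $\mu=\sum\La^{-j}\mu_j$, with $a_0:=f_0v$. Eq.~\eqref{amp} requires $Pa_1+(L-\mu_0\Si)a_0=0$, which is solvable by the choice of $f_0$. For $j\geq1$ it requires
\[
Pa_{j+1}+(L-\mu_0\Si)a_j=\mu_j\Si a_0+F_j\,,
\]
where $F_j$ depends only on the $a_i$ and $\mu_i$ with $i<j$. The previous equation determines $a_j$ up to a term $f_jv$. Multiplying by $\bar v$, we see that the present one can be solved for $a_{j+1}$ if and only if $(T-\mu_0)f_j$ equals $\mu_jf_0$ plus a known function. A unique choice of $\mu_j$ makes this sum orthogonal to $f_0$, and we then solve for $f_j\perp f_0$.

Truncating the series after $j=41$ gives~\eqref{q1} and~\eqref{q2}. By self-adjointness the imaginary part of $E$ is $O(\La^{-40})$, so we may replace $E$ by its real part. Eq.~\eqref{q3} follows from the formula for $\mu_0$ and~\eqref{torus}, with
\[
R:=\int\big(\Real(\bar v\cdot\cD v)-h\,\bar v\cdot\Theta v\big)\,m\,dx\,.
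\]
Finally, each $\mu_j$ depends smoothly on $\Theta$, and $\partial_t\Theta=\La\,\partial_t\Si_{g+t}|_{t=0}+O(1)$. Hence the terms with $j\geq1$ contribute $O(1)$ to $\nabla_tE$, while $\nabla_t\mu_0=\La G+O(1)$ by~\eqref{HF}.
\end{proof}

\subsection{From quasimodes to eigenforms}

Fix a smooth metric $g$ and a compact set $K$ of symmetric matrices such that $g+t\in\cU$ for all $t\in K$. For each $\La\in\{2,4,8,\dots\}$, tile the space of symmetric matrices by cubes of side $1/\La$, and pick a point $t_Q\in Q\cap K$ in each cube $Q$ that meets $K$.

We apply Theorem~\ref{T.KAM} to the metric $g+t_Q$. Let $\cL_Q$ be the set of $k\in\ZZ^3$ at distance at most $1$ from $\La c(\Om)$. For each such $k$ choose $\om_k\in\Om$ with $|k-\La c(\om_k)|\leq1$. Lemma~\ref{L.quasi}, with base metric $g+t_Q$, yields quasimodes $W_k$ and numbers $E_k(t)$ for all the metrics $g+t$ with $t\in Q$. All the estimates are uniform in $Q$.

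\begin{lemma}\label{L.sep}
For almost every $t\in K$ the following holds for all large dyadic $\La$. If $Q$ is the cube containing $t$, then
\[
|E_k(t)-E_{k'}(t)|>\La^{-8}\qquad\text{for all distinct }k,k'\in\cL_Q\,.
\]
\end{lemma}

\begin{proof}
We use primes for the objects associated with $k'$. Note that
\begin{equation}\label{kk}
k'-k=\La(c'-c)+O(1)\,.
\end{equation}

Suppose first that $|k-k'|\geq C_0$, where $C_0$ is a large constant. By~\eqref{q4}, \eqref{bilip} and~\eqref{kk}, the derivative of $E_k-E_{k'}$ in the direction of the unit vector parallel to $G(\om)-G(\om')$ is at least $1$ throughout $Q$. The inequality in the statement therefore fails on a fraction $O(\La^{-7})$ of $Q$ at most. There are $O(\La^6)$ pairs, so the set of $t\in K$ for which it fails for some pair of this kind has measure $O(\La^{-1})$. This bound is summable over dyadic $\La$, and the Borel--Cantelli lemma applies.

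Suppose now that $0<|k-k'|<C_0$, so that $\om'-\om=O(\La^{-1})$. We integrate the identity
\[
\tfrac12(h'^2-h^2)=\eta^\sharp\cdot(\eta'-\eta)+O(\La^{-2})
\]
against $m\,dx$. By~\eqref{torus}, this gives $h(h'-h)=\om\cdot(c'-c)+O(\La^{-2})$. Substituting into~\eqref{q3}, we obtain
\[
E_{k'}-E_k=\frac{\om\cdot(k'-k)}{h}+O(\La^{-1})\,.
\]
As $|\om\cdot(k'-k)|\geq\gamma C_0^{-3}$, the difference is bounded away from zero on all of $Q$.
\end{proof}

\begin{lemma}\label{L.modes}
Let $\delta>0$, and take $\beta,\gamma,\theta$ small enough in terms of $\delta$. For almost every $t\in K$, all large dyadic $\La$ and all $\la\in[\La/2,\La]$, the following holds. Among the eigenvalues in $(0,\la]$ of the system~\eqref{system} for the metric $g+t$, a fraction at least $1-\delta$ can be grouped in pairs indexed by distinct vectors $k\in\cL_Q$. The eigenvalues of the $k$-th pair equal $|k|+O(\theta\La)$, and each of their real eigenvectors has a multiple $W$ with
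\begin{equation}\label{close}
\|W-\Real(zW_k)\|_{C^4}=O(\La^{-10})
\end{equation}
for some complex number $z$ of modulus $1$.
\end{lemma}

\begin{proof}
Take $t$ as in Lemma~\ref{L.sep}. The closed intervals $I_k$ of length $\La^{-8}$ centered at $E_k(t)$ are pairwise disjoint. They lie in $(0,\infty)$ because $h\geq\beta/2$. Let $\Pi_k$ be the spectral projection on $I_k$.

The real and imaginary parts of $v$ are independent, so~\eqref{q2} implies
\begin{equation}\label{lower}
\min_{\TT^3}|\Real(zW_k)|\geq C^{-1}|z|\qquad\text{for all }z\in\mathbb C\,.
\end{equation}
In particular, the functions $\Real(zW_k)$ form a real plane. Since $\cD$ and $\Si_{g+t}$ are real, \eqref{q1} and the spectral theorem give
\[
\|(1-\Pi_k)\Real(zW_k)\|_{L^2}\leq C\La^{-32}|z|\,.
\]
Hence each $I_k$ contains at least two eigenvalues.

If it contains exactly two, every real eigenvector with eigenvalue in $I_k$ has the form $\Pi_k\Real(zW_k)$, and we may assume that $|z|=1$. Both this eigenvector and $W_k$ have $H^{12}$ norm $O(\La^{12})$. By interpolation, the difference in~\eqref{close} is $O(\La^{-10})$ in $H^6$, which embeds in $C^4$.

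It remains to count. We have $E_k=|k|+O(\theta\La)$ for large $\La$. The map $c$ is $O(\theta)$-close to the identity in $C^1$, and $D\setminus\Om$ has measure $O(\gamma)$. Thus, given $\delta'>0$ and choosing $\beta,\gamma,\theta$ small, the set $\La c(\Om)$ covers the half-ball $\{\xi_1>0,\ |\xi|\leq\La\}$ up to an arbitrarily small fraction of its volume. The unit cubes centered at the points of $\cL_Q$ cover $\La c(\Om)$. It follows that at least $(\frac{2\pi}3-\delta')\la^3$ of the intervals $I_k$ lie in $(0,\la]$.

By~\eqref{Weyl}, there are at most $(\frac{4\pi}3+\delta')\la^3$ eigenvalues in $(0,\la]$. So at most $3\delta'\la^3$ of these intervals contain more than two eigenvalues. The remaining ones account for at least $(\frac{4\pi}3-8\delta')\la^3$ eigenvalues, and the lemma follows by taking $\delta'$ small.
\end{proof}

\subsection{Critical points of the scalar eigenfunctions}

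The particular choice of $b$ in~\eqref{U} is used only in the next lemma.

\begin{lemma}\label{L.crit}
Let $W=(f,w)$ satisfy~\eqref{close} in the scalar case. If $\theta$ is small and $\La$ is large, then $f$ has exactly $8k_1$ critical points and $2\gcd(k)$ nodal domains. The critical points are nondegenerate and lie off the nodal set.
\end{lemma}

\begin{proof}
In this proof $g$ denotes the base metric $g+t_Q\in\cU$, and $\om:=\om_k$. By~\eqref{vscalar} and~\eqref{q2}, the modulus of the first component of $W_k$ is, to leading order,
\[
A:=\big(m/(2|g|^{1/2})\big)^{1/2}\,.
\]
We start by computing $A$. Theorem~\ref{T.KAM} shows that $c-\om$, $d\psi$ and $d\log A$ are $O(\theta)$. The equation $|\eta|_g^2=h^2$ therefore gives
\[
2\,\om\cdot\nabla\psi=\theta|\om|^2b+O(\theta^2)\,,
\]
where the constant term has been eliminated by averaging. By~\eqref{cohom},
\[
\psi=\mathrm{const}+\frac\theta2|\om|^2\sum_{i=2,3}\frac{\sin x_i}{\om_i}+O(\theta^2)\qquad\text{in }C^{20}\,.
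\]
Next, \eqref{torus} says that $\Div(A^2\sigma\eta)=0$, and $\sigma=(1+\theta b/2)I+O(\theta^2)$. Hence
\[
\om\cdot\nabla\Big(2\log A+\frac{\theta b}2\Big)+\Div\nabla\psi=O(\theta^2)\,,
\]
and a second application of~\eqref{cohom} yields
\begin{equation}\label{logA}
\log A=\mathrm{const}-\theta\sum_{i=2,3}\nu_i\cos x_i+O(\theta^2)\quad\text{in }C^3\,,\qquad \nu_i:=\frac14\Big(1+\frac{|\om|^2}{\om_i^2}\Big)\,.
\end{equation}
Here $\frac14\leq\nu_i\leq C$, because $|\om_i|\geq\gamma$.

Add the small real error in~\eqref{close} to the first component of $zW_k$. This gives a nowhere vanishing complex function $\tilde Ae^{i\phi}$, with $\tilde A>0$, whose real part is exactly $f$. The closed form $d\phi$ has cohomology class $k$. By~\eqref{q2}, the $1$-forms
\[
p:=d\log\tilde A\,,\qquad q:=\La^{-1}d\phi
\]
satisfy $p=d\log A+O(\La^{-1})$ and $q=\om+O(\theta)+O(\La^{-1})$ in $C^1$. In particular $q_1>0$.

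Since $f=\tilde A\cos\phi$, setting $\vartheta:=\phi-\arctan(p_1/(\La q_1))$ we find
\begin{align*}
\partial_1f&=-\tilde A\,(p_1^2+\La^2q_1^2)^{1/2}\sin\vartheta\,,\\
\partial_if-\frac{q_i}{q_1}\,\partial_1f&=\tilde A\cos\phi\,\Big(p_i-\frac{q_i}{q_1}\,p_1\Big)\,,\qquad i=2,3\,.
\end{align*}
When $\sin\vartheta=0$ we have $\cos\phi\neq0$. So the critical points lie off the nodal set, and they are the solutions of
\begin{equation}\label{crit}
\vartheta\in\pi\ZZ\,,\qquad F_i:=\theta^{-1}\Big(p_i-\frac{q_i}{q_1}\,p_1\Big)=0\quad(i=2,3)\,.
\end{equation}
A critical point is nondegenerate if these three equations are transverse there.

By~\eqref{logA}, for large $\La$ we have $F_i=\nu_i\sin x_i+O(\theta)$ in $C^1$. The equations $F_2=F_3=0$ thus cut out, transversally, four closed curves. These are graphs over the $x_1$-circle with slope $O(\theta)$, close to the circles $x_2,x_3\in\{0,\pi\}$. Along each curve,
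\[
\frac{d\vartheta}{dx_1}=\La\big(\om_1+O(\theta)\big)>0\,,
\]
and the total increment of $\vartheta$ is $2\pi k_1$. Each curve therefore carries exactly $2k_1$ solutions of~\eqref{crit}, all of them transverse.

Finally, $\phi:\TT^3\to\RR/2\pi\ZZ$ is a submersion, hence a fibration, and it induces on $\pi_1$ the homomorphism $l\mapsto k\cdot l$. Its fibers consequently have $\gcd(k)$ components. The same is then true of each of the sets $\{\cos\phi>0\}$ and $\{\cos\phi<0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.zeros}]
Take $\delta<\ep/2$ and apply Lemma~\ref{L.modes} to each of the three systems~\eqref{system}. For $\cD=\pm\nabla\times$, the eigenforms in~\eqref{close} have no zeros by~\eqref{lower}. In the scalar case, we label the two eigenvalues of the $k$-th pair by $k$ and $-k$. These labels are all distinct because $k_1>0$, and Lemma~\ref{L.crit} applies. For small $\theta$, we obtain $P(\ep,\la)$ for almost every $t\in K$ and all large $\la$. Exhausting the admissible matrices by compact sets proves~(b).

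For $j\geq1$, let $\cO_j$ be the set of $C^r$ metrics in $\cU$ that satisfy $P(\ep,\la)$ for some $\la>j$ that is not an eigenvalue of any of the three systems. This set is dense in $\cU\cap\cG^r(\TT^3)$ by~(b).

It is also open. Indeed, the unit sphere of each eigenspace is compact, and the eigenforms of a nearby metric are close to these spheres. Having no zeros is a $C^0$-open condition. Having a given number of nondegenerate critical points, a regular nodal set and a given number of nodal domains is a $C^2$-open condition. The intersection of the sets $\cO_j$ is the residual set required in~(a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.Yau}]
The first assertion is immediate. Suppose that $P(\ep,\la)$ holds with $\la$ large. The labels in~(ii) lie in the ball of radius $(1+\ep)\la$. By~\eqref{Weyl}, with $\theta$ small in terms of $\ep$, they omit only $O(\ep\la^3)$ of its lattice points. If $\ep$ is small, there are therefore labels $k$ and $k'$ with
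\[
|k|\leq\frac\la2\,,\quad |k_1|\geq\frac\la4\,,\qquad |k'|\geq\frac{3\la}4\,,\quad |k_1'|\leq C\ep\la\,,
\]
where $C$ is an absolute constant. The eigenfunction labeled by $k$ has the smaller eigenvalue and at least $2\la$ critical points, whereas the other one has at most $8C\ep\la$. This happens for arbitrarily large $\la$. The last assertion holds because the vectors with $\gcd(k)=1$ have density $1/\zeta(3)$.
\end{proof}

\section{The stream lines of the eigenforms}
\label{S.flow}

We use the following facts about a contact form $\alpha$ on a closed $3$-manifold $Y$.
\begin{enumerate}
\item[(R1)] For a residual set of $f\in C^\infty(Y)$, the closed Reeb orbits of $e^f\alpha$ are nondegenerate and their union is dense~\cite{Ir15}.
\item[(R2)] For a residual set of $f\in C^\infty(Y)$, every hyperbolic closed Reeb orbit of $e^f\alpha$ has a transverse homoclinic orbit~\cite{CHR25}. This refines the generic positivity of the entropy proved in~\cite{CDHR24}.
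\end{enumerate}

\begin{lemma}\label{L.Reeb}
Let $B\subset Y$ be a nonempty open set. There are arbitrarily $C^\infty$-small functions $f$ such that the Reeb flow of $e^f\alpha$ has a hyperbolic closed orbit that meets $B$ and has a transverse homoclinic orbit.
\end{lemma}

\begin{proof}
By (R1), after a small perturbation there is a nondegenerate closed orbit through $B$. If it is elliptic, we argue in the classical way (cf.~\cite{Ze73}). The jet of its return map can be varied freely by small conformal factors that are trivial to first order along the orbit. We may thus assume that it has no resonances of order at most $4$ and has nonzero twist. These conditions are stable, so we may also assume that all closed orbits are nondegenerate. The twist theorem and the Poincar\'e--Birkhoff theorem then give periodic points of index $-1$, hence hyperbolic, arbitrarily close to the elliptic orbit. Those that are close enough have orbits meeting $B$.

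In either case we obtain a hyperbolic closed orbit through $B$. It persists under small perturbations, and (R2) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.flow}]
Fix a distance on $M$ and a countable base of open balls. Given $n\neq0$, a ball $B$ of this base and an integer $j\geq1$, define two subsets of $\cS_n$:
\begin{itemize}
\item $\cA(n,B,j)$ consists of the metrics for which some stream line of $u_n$ through $B$ contains a point at distance less than $1/j$ from a zero of $u_n$.
\item $\cH(n,B)$ consists of the metrics for which $u_n$ has a hyperbolic periodic orbit that meets $B$ and has a transverse homoclinic orbit.
\end{itemize}
Both sets are open, since $u_n^\sharp$ depends continuously on the metric in $C^1$ and its zeros are hyperbolic. We claim that their union is dense.

Let $\cO\subset\cS_n$ be a nonempty open set disjoint from $\cA(n,B,j)$. We must show that it meets $\cH(n,B)$. Take a smooth $g\in\cO$, let $u:=u_n$, and denote by $N_\rho$ the open $\rho$-neighborhood of the zero set of $u$, which may be empty. Note that $B$ is disjoint from $N_{1/j}$.

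Apply Lemma~\ref{L.ext} with $N:=N_{1/(4j)}$ to obtain $(Y,\alpha)$. Let $\varrho$ be a smooth function on $M$ that vanishes near $\overline N$ and equals $1$ outside $N_{1/(2j)}$. For small $f\in C^\infty(Y)$, the product $\varrho f$ is a smooth function on $M$. By Lemma~\ref{L.metric}, the form $u':=e^{\varrho f}u$ is an eigenform of a metric $g'\in\cO$, with the same eigenvalue as $u$. This eigenvalue is $\la_n(g')$ because $\la_n(g)$ is simple.

The forms $u'$ and $u$ have the same zeros, and $g'\notin\cA(n,B,j)$. Hence all the stream lines of $u'$ through $B$ remain in the compact set $M\setminus N_{1/j}$. On a neighborhood of this set, $u'=e^f\alpha$. It follows that every Reeb orbit of $e^f\alpha$ through $B$ is a reparametrized stream line of $u'$, and that the two flows agree near it up to a time change.

Now choose $f$ as in Lemma~\ref{L.Reeb}. The closed orbit meets the open set $B$, and so does the homoclinic orbit, which is asymptotic to it. Both are therefore stream lines of $u'$. Hyperbolicity and transversality are unaffected by a time change, so $g'\in\cH(n,B)$. This proves the claim.

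Let $g$ belong to the residual set
\[
\bigcap_{n,B,j}\big(\cA(n,B,j)\cup\cH(n,B)\big)\,,
\]
and let $u=u_n$. Let $H$ be the closure of the union of the hyperbolic periodic orbits of $u$ that have a transverse homoclinic orbit. If a ball $B$ of the base is disjoint from $H$, then $g\in\cA(n,B,j)$ for all $j$. Thus the open set of points whose stream line enters $N_{1/j}$ is dense in $M\setminus H$. By the Baire category theorem, the points whose stream line has a zero in its closure are dense in $M\setminus H$. This proves~(i).

Let $F$ be a continuous first integral. On a dense subset of $M\setminus H$, it takes only the finitely many values that it has at the zeros of $u$. So $F$ is locally constant on $M\setminus H$. If $F$ is of class $C^1$, then at a point of a hyperbolic periodic orbit $dF$ is invariant under the linearized return map, which does not have $1$ as an eigenvalue. Hence $dF=0$ on $H$ as well, and~(ii) follows.

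If $H\neq\emptyset$, the flow contains a horseshoe and has positive topological entropy. When $u$ has no zeros, (i) shows that $H=M$. It remains to consider the case $H=\emptyset$, in which we have just seen that continuous first integrals are constant.

Choose $\delta>0$ so that the zeros are the only orbits contained in the closure of $N_{2\delta}$. The set $V_\tau$ of points whose orbit stays in this closure for all times in $[-\tau,\tau]$ then has volume tending to $0$ as $\tau\to\infty$. Suppose that all the images of a nonempty open set $B$ under the flow have diameter less than $\delta$. By~(i), some point of $B$ has a stream line with a zero in its closure. For every $\tau$, this stream line stays in $N_\delta$ during some time interval of length $2\tau$. The image of $B$ at the midpoint of that interval is contained in $V_\tau$. For large $\tau$ this contradicts the conservation of volume, which proves~(iii).
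\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar65} V.I. Arnold, Sur la topologie des \'ecoulements stationnaires des fluides parfaits, C. R. Acad. Sci. Paris 261 (1965) 17--20.

\bibitem{Ba19} C. B\"ar, The curl operator on odd-dimensional manifolds, J. Math. Phys. 60 (2019) 031501.

\bibitem{BEM15} M.S. Borman, Y. Eliashberg, E. Murphy, Existence and classification of overtwisted contact structures in all dimensions, Acta Math. 215 (2015) 281--361.

\bibitem{CK26} R. Cardona, W. Kepplinger, Contact topology and intrinsic characterization of transversely vanishing curl eigenforms, arXiv:2610.36212.

\bibitem{CDHR24} V. Colin, P. Dehornoy, U. Hryniewicz, A. Rechtman, Generic properties of 3-dimensional Reeb flows: Birkhoff sections and entropy, Comment. Math. Helv. 99 (2024).

\bibitem{CHR25} V. Colin, U. Hryniewicz, A. Rechtman, Homoclinic orbits, Reeb chords and nice Birkhoff sections for Reeb flows in 3D, arXiv preprint (2025).

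\bibitem{CV77} Y. Colin de Verdi\`ere, Quasi-modes sur les vari\'et\'es riemanniennes, Invent. Math. 43 (1977) 15--52.

\bibitem{EP12} A. Enciso, D. Peralta-Salas, Nondegeneracy of the eigenvalues of the Hodge Laplacian for generic metrics on 3-manifolds, Trans. Amer. Math. Soc. 364 (2012) 4207--4224; arXiv:1003.4206.

\bibitem{EPR23} A. Enciso, D. Peralta-Salas, \'A. Romaniega, Beltrami fields exhibit knots and chaos almost surely, Forum Math. Sigma 11 (2023).

\bibitem{EG00} J. Etnyre, R. Ghrist, Contact topology and hydrodynamics I: Beltrami fields and the Seifert conjecture, Nonlinearity 13 (2000) 441--458.

\bibitem{EG05} J. Etnyre, R. Ghrist, Generic hydrodynamic instability of curl eigenfields, SIAM J. Appl. Dyn. Syst. 4 (2005) 377--390.

\bibitem{Go23} S. Gomes, Generic KAM Hamiltonians are not quantum ergodic, Anal. PDE 16 (2023).

\bibitem{GH22} S. Gomes, A. Hassell, Semiclassical scarring on tori in KAM Hamiltonian systems, J. Eur. Math. Soc. 24 (2022).

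\bibitem{GY26} P. Gu, S.-T. Yau, Many critical points for eigenfunctions on closed surfaces, arXiv:2612.03571.

\bibitem{Ir15} K. Irie, Dense existence of periodic Reeb orbits and ECH spectral invariants, J. Mod. Dyn. 9 (2015) 357--363.

\bibitem{JN99} D. Jakobson, N. Nadirashvili, Eigenfunctions with few critical points, J. Differential Geom. 53 (1999) 177--182.

\bibitem{JZ20} J. Jung, S. Zelditch, Boundedness of the number of nodal domains for eigenfunctions of generic Kaluza--Klein 3-folds, Ann. Inst. Fourier 70 (2020) 971--1027.

\bibitem{La93} V.F. Lazutkin, KAM theory and semiclassical approximations to eigenfunctions, Springer, Berlin, 1993.

\bibitem{MO05} J. Marklof, S. O'Keefe, Weyl's law and quantum ergodicity for maps with divided phase space, Nonlinearity 18 (2005) 277--304.

\bibitem{Po82} J. P\"oschel, Integrability of Hamiltonian systems on Cantor sets, Comm. Pure Appl. Math. 35 (1982) 653--696.

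\bibitem{Uh76} K. Uhlenbeck, Generic properties of eigenfunctions, Amer. J. Math. 98 (1976) 1059--1078.

\bibitem{Ya82} S.-T. Yau, Problem section, in: Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton Univ. Press, 1982, 669--706.

\bibitem{Ze73} E. Zehnder, Homoclinic points near elliptic fixed points, Comm. Pure Appl. Math. 26 (1973) 131--182.

\end{thebibliography}

\end{document}
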